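\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\allowdisplaybreaks[1]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Generic stickiness of nonlocal minimal surfaces in every dimension and a Lipschitz threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider minimizers of the fractional perimeter in a smooth bounded domain of $\R^n$, with an exterior datum that crosses the boundary transversally. We prove a strict comparison principle at the boundary: if a minimizer does not stick at a given point, then adding any amount of far-away mass to the datum makes it stick there, and at all crossing points within a distance proportional to the added mass.

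Consequently, along an increasing family of data, the points where stickiness fails lie in the level sets of a single Lipschitz function. For almost every parameter they form a rectifiable set of finite $(n-3)$-dimensional measure, and this dimension is optimal. The results hold for all $n\ge2$ and $s\in(0,1)$, with no graph assumption. They answer the question of generic stickiness beyond the case of planar graphs, which is due to Dipierro, Savin and Valdinoci.
\end{abstract}

\section{Introduction}

Nonlocal minimal surfaces, introduced by Caffarelli, Roquejoffre and Savin in~\cite{CRS}, are the boundaries of sets that minimize a long-range interaction with their complement. They describe the interfaces of nonlocal phase transitions (see~\cite{SV}) and the equilibria of threshold dynamics driven by fractional diffusion (see~\cite{CS}). Inside the domain, their theory has much in common with that of classical minimal surfaces.

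At the boundary the two theories differ. In a uniformly convex domain, a classical area minimizer is smooth near its prescribed boundary and leaves the wall transversally (see~\cite{HS}). A nonlocal minimizer may instead run along the wall before it enters the domain. This {\em stickiness} was discovered in~\cite{DSV17}. Further examples were found for small values of the fractional parameter in~\cite{BLV}, and for a cylinder with the complement of a slab as datum by Dipierro, Onoue and Valdinoci in~\cite{DOV}.
\medskip

These examples raise the question of whether stickiness is the typical behavior. For {\em graphs in the plane} the answer is yes: by~\cite[Theorem~1.1]{DSV20a}, if such a graph attains its datum continuously, then every nontrivial, nonnegative, far-away perturbation of the datum creates a jump. The proof shows that continuity implies differentiability, so that the equation holds at the boundary point. For graphs with a flat wall and a locally vanishing datum, this implication was extended to $\R^3$ in~\cite{DSV20b} and recently to all dimensions in~\cite{DSV26}. For general minimizers, a strict maximum principle is known in the interior (see~\cite{DSVmax}), and so are generic uniqueness and improved generic interior regularity (see~\cite{DFV}). We know of no result in the literature on generic stickiness without a graph assumption. Nor do we know of a sharp bound, even for graphs in $\R^3$, on the set where stickiness fails for generic data.

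In this paper we settle both points, in every dimension.
\medskip

The framework is as follows. Let $n\ge2$, $s\in(0,1)$ and $K(z):=|z|^{-n-s}$. We set
$$ L(S,S'):=\int_S\int_{S'}K(x-y)\,dx\,dy,\qquad
P_s(E;U):=L(E\cap U,E^c)+L(E\setminus U,U\setminus E).$$
Sets are identified when they differ by a null set. Let $\Omega\subset\R^n$ be a bounded open set of class $C^\infty$. A {\em minimizer with datum $G$} is a set that minimizes $P_s(\,\cdot\,;\Omega)$ among those that agree with $G$ outside $\Omega$. Minimizers exist by~\cite{CRS}, but they need not be unique.

We keep the datum fixed near the domain. Let $N\supset\overline\Omega$ be a bounded open set, and let $a,b\in C^\infty(\R^n)$ have $0$ as a regular value, with $\Omega=\{a>0\}$. We assume that $\nabla a$ and $\nabla b$ are linearly independent on
$$\Gamma:=\{a=b=0\}\ne\varnothing,$$
which is then a compact manifold of dimension $n-2$. A measurable set $G$ is an {\em admissible datum} if $G\cap N=\{b<0\}\cap N$. Thus $\Gamma$ is where $\partial G$ crosses $\partial\Omega$. The shape of $G$ inside $\Omega$ plays no role. For admissible data $G\subset G'$ we put
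$$\delta(G,G'):=\int_{G'\setminus G}\frac{dy}{(1+|y|)^{n+s}}.$$

Given $p\in\Gamma$, we say that $E$ is {\em full at $p$} if $\Omega\cap B_r(p)\subset E$ for some $r>0$, and {\em empty at $p$} if $\Omega\cap B_r(p)\subset E^c$ for some $r>0$. In both cases $\partial E$ follows the wall near $p$, and we say that $E$ {\em sticks} at $p$. We denote by $Z(E)$ the closed set of points of $\Gamma$ at which $E$ does not stick.

Our first result is a quantitative strict comparison principle at the boundary.

\begin{theorem}\label{T1}
There exists $c>0$, depending only on $n$, $s$, $N$, $a$ and $b$, with the following property. Let $G\subset G'$ be admissible data with $\delta(G,G')>0$, and let $E$ and $F$ be minimizers with data $G$ and $G'$. If $p,q\in\Gamma$ and
$$|p-q|\le c\,\delta(G,G'),$$
then $E$ is empty at $p$ or $F$ is full at $q$.
\end{theorem}

Taking $p=q$, we see that {\em if $E$ does not stick at $p$, then $F$ does}. No point of $\Gamma$ is excluded, and nothing is assumed about the regularity or the tangent cones of $E$ at $p$. The linear dependence on $\delta$ gives the following description of a whole family of minimizers.

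\begin{theorem}\label{T2}
Let $(G_t)_{t\in[0,1]}$ be an increasing family of admissible data, with $\delta(G_t,G_{t'})\ge m(t'-t)$ for some $m>0$ and all $t<t'$. Then there is a function $\tau:\Gamma\to[0,1]$, with Lipschitz constant at most $1/(cm)$, such that every minimizer $E_t$ with datum $G_t$ is
$$\text{full at all points of }\{\tau<t\}\qquad\text{and}\qquad\text{empty at all points of }\{\tau>t\}.$$
In particular $Z(E_t)\subset\{\tau=t\}$. If $n=2$, this level set is empty for all but finitely many $t$. If $n\ge3$, it is $(n-3)$-rectifiable for almost every $t$, and
\begin{equation}\label{coarea}
\int_0^1\HH^{n-3}(\{\tau=t\})\,dt\le\frac{\HH^{n-2}(\Gamma)}{cm}.
\end{equation}
\end{theorem}

For instance, in $\R^3$ {\em a generic minimizer sticks along the whole curve $\Gamma$, except at finitely many points}. The exceptional set cannot be removed: Proposition~\ref{sharp} gives, for every $n\ge3$, a family with $\HH^{n-3}(Z(E_t))>0$ for all $t\in(0,1)$.

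For nonlocal minimal graphs we obtain the following version of~\cite[Theorem~1.1]{DSV20a} in every dimension, for smooth data.

\begin{corollary}\label{graphs}
Let $\omega\subset\R^{n-1}$ be a smooth bounded open set. Let $v,\psi\in C^\infty(\R^{n-1})$ be bounded, with $\psi\ge0$, $\psi\not\equiv0$ and $\psi=0$ near $\overline\omega$. For $t\in[0,1]$, let $u_t$ be the nonlocal minimal graph over $\omega$ with exterior datum $v+t\psi$. Then there is a Lipschitz function $\tau$ on $\partial\omega$ such that the interior trace of $u_t$ is strictly larger than $v$ on $\{\tau<t\}$, and strictly smaller than $v$ on $\{\tau>t\}$.
\end{corollary}

The proofs develop the mechanism of~\cite{DOV}. There, a ball or a barrier is slid until it touches the minimizer, the singular part of the curvature is cancelled at the contact point, and mass located farther away gives a contradiction. Here we slide all at once a family of balls, centered at the points of a deformed copy of {\em another minimizer}. Their radii are proportional to the distance from $\Gamma$. The room that they provide lets us make the deformation conformal at the contact point, and this yields the cancellation even if the surfaces have singularities. The added mass is then shown to dominate the remaining error at every scale.

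Families of balls with variable radius, and their use to enlarge a cone of monotonicity, go back to Caffarelli's work on free boundaries~\cite{Caf}; they are related to the doubling of variables in~\cite{CIL}. Describing a monotone family by a threshold function is an idea from the generic regularity theory of~\cite{Mon,FRS}, used for interior singularities of nonlocal minimal surfaces in~\cite{DFV}.

Section~\ref{S2} collects the auxiliary results. Theorems~\ref{T1} and~\ref{T2} are proved in Sections~\ref{S3} and~\ref{S4}, and Section~\ref{S5} discusses the optimality of Theorem~\ref{T2}.

\section{Auxiliary results for the proof of Theorem~\ref{T1}}\label{S2}

Interior, closure and boundary of a measurable set are meant in the measure-theoretic sense. The letters $c$ and $C$ denote positive constants that may change from line to line. The nonlocal mean curvature is the principal value
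$$H_E(x):=\int_{\R^n}(\chi_{E^c}-\chi_E)(y)\,K(y-x)\,dy.$$

It is useful to view the exterior condition as a double obstacle. For $\eta\ge0$ let
\begin{equation}\label{obst}
O^-_\eta:=\{a<-\eta\}\cap\{b<-\eta\},\qquad O^+_\eta:=\{a>\eta\}\cup\{b<-\eta\},\qquad O^\pm:=O^\pm_0.
\end{equation}
We say that $E$ {\em minimizes between $O^\pm_\eta$ in $U$} if it minimizes $P_s(\,\cdot\,;U)$ among the sets that agree with $E$ outside $U$ and lie between $O_\eta^-$ and $O_\eta^+$ in $U$. A minimizer with admissible datum minimizes between $O^\pm$ in every smooth $U\Subset N$. When $a$ and $b$ are independent linear functions we speak of the {\em model problem}. In that case $\Gamma$ is a linear subspace, and a {\em global minimizer} is a set that minimizes between $O^\pm$ in every ball.

A set is a {\em supersolution} in an open set $W$ if its energy cannot be lowered by adding a set compactly contained in $W$. It is a {\em subsolution} if its complement is a supersolution. A set that minimizes between $O^\pm_\eta$ in $U$ is a supersolution in $U\cap O^+_\eta$ and a subsolution in $U\setminus\overline{O^-_\eta}$. We use the following known facts, and their versions for complements.

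\begin{itemize}
\item[(F1)] If $E$ is a supersolution in $B_r(x)$ and $x\notin\inte E$, then $|B_r(x)\setminus E|\ge cr^n$. See~\cite[Theorem~4.1]{CRS}.
\item[(F2)] If $E$ is a supersolution near $x\in\partial E$ and contains a ball whose boundary passes through $x$, then
$$\limsup_{\rho\to0}\int_{\R^n\setminus B_\rho(x)}(\chi_E-\chi_{E^c})(y)\,K(y-x)\,dy\le0.$$
See~\cite[Theorem~5.1]{CRS}.
\item[(F3)] Where $E$ minimizes without constraints, $\partial E$ is a null set. Its smooth points are dense in it, and $H_E=0$ at these points. If such minimizers converge in $L^1_{\rm loc}(\R^n)$ to a half-space, their boundaries converge locally as $C^2$ graphs. See~\cite[Sections~4 and~6]{CRS} and~\cite{BFV}.
\end{itemize}

Suppose that the ball in (F2) has radius $1$. As in~\cite{DOV}, we cancel it against its reflection through $x$. The integral of $K(\cdot-x)$ over the part of $B_\rho(x)$ outside the two balls is at most $C\rho^{1-s}$. Hence
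\begin{equation}\label{touch}
\int_{\R^n\setminus B_\rho(x)}(\chi_E-\chi_{E^c})(y)\,K(y-x)\,dy\le C\rho^{1-s}\qquad\text{for all }\rho\in(0,1).
\end{equation}

We also recall the usual comparison argument. Let $S\subset E\setminus F$ have finite $s$-perimeter, and suppose that $E\setminus S$ and $F\cup S$ are competitors for the minimizers $E$ and $F$. Adding $L(S,E^c)\le L(S,E\setminus S)$ and $L(S,F)\le L(S,F^c\setminus S)$ gives
\begin{equation}\label{cut}
L(S,F\setminus E)\le L\big(S,(E\setminus F)\setminus S\big).
\end{equation}
With $S=E\setminus F$, this shows that minimizers with data $G\subset G'$, where $\delta(G,G')>0$, satisfy $E\subset F$ (see also~\cite{DFV}). We use this fact freely.

\begin{lemma}\label{comp}
Let $U$ be smooth and bounded. Let $E_k$ minimize in $U$ between obstacles $O_k^-\subset O_k^+$ which have uniformly bounded classical perimeter in $U$ and converge in $L^1(U)$ to $O^-_\infty\subset O^+_\infty$. Then $P_s(E_k;U)$ is bounded, so that $E_k$ is precompact in $L^1(U)$. If $E_k\to E$ in $L^1_{\rm loc}(\R^n)$, then $E$ minimizes between $O^\pm_\infty$ in $U$, and $P_s(E_k;U)\to P_s(E;U)$.
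\end{lemma}

\begin{proof}
We adapt~\cite[Theorem~3.3]{CRS}. Comparison with the lower obstacle gives the energy bound. Let $S$ be a competitor for $E$. Let $S_k$ equal $(S\cup O_k^-)\cap O_k^+$ in $U$ and $E_k$ outside $U$. With $Z_k^-:=U\cap O_k^-\setminus O_\infty^-$ and $Z_k^+:=U\cap O_\infty^+\setminus O_k^+$, we have
$$P_s(E_k;U)\le P_s(S_k;U)\le P_s(S;U)+\sum_\pm P_s(Z_k^\pm;\R^n)+L\big(U,(E_k\triangle E)\setminus U\big).$$
The last term tends to zero by dominated convergence. So does the sum, since $P_s(Z;\R^n)\le C|Z|^{1-s}\operatorname{Per}(Z)^s$. Lower semicontinuity gives the minimality of $E$, and the choice $S=E$ gives the convergence of the energies.
\end{proof}

A {\em blow-up sequence} is a sequence of sets that minimize in balls $B_{R_k}$, with $R_k\to\infty$, between obstacles $O_k^\pm$ defined as in~\eqref{obst} by $a_k$, $b_k$ and $\eta_k$. Here we require that $\eta_k\to0$ and that $a_k$, $b_k$ converge in $C^2_{\rm loc}$ to independent linear functions. By Lemma~\ref{comp}, a subsequence converges to a global minimizer of the model problem.

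The next lemma says that stickiness is stable. Its proof is the sliding argument of~\cite[Section~2]{DOV}; see also~\cite[Proposition~3.1]{DSV20a}.

\begin{lemma}\label{stable}
Let $E_k\to E$ be a blow-up sequence. If $E=O^+$ near the origin, then $E_k=O_k^+$ in a fixed neighborhood of the origin for large $k$. The same holds for $O^-$ and $O_k^-$.
\end{lemma}

\begin{proof}
By passing to complements it suffices to treat $O^+$. After a dilation, $E=O^+$ in $B_R$, with $R$ as large as we wish. For $z\in\overline{O^+}\cap\overline{B_6}$, the set $O^+$ contains a half-space bounded by a hyperplane through $z$, together with a further subset of $B_8\setminus B_7$ of measure at least $c$. Therefore, for $R$ large and all $\rho\in(0,1)$,
\begin{equation}\label{wedgegain}
\int_{\R^n\setminus B_\rho(z)}(\chi_E-\chi_{E^c})(y)\,K(y-z)\,dy\ge c-CR^{-s}\ge\frac c2.
\end{equation}
For large $k$, each point of $O_k^+\cap B_1$ lies in a unit ball whose closure is contained in $\{a_k>\eta_k\}$ or in $\{b_k<-\eta_k\}$. Translate this ball by one unit in the direction of $\nabla a$ or of $-\nabla b$, respectively. By (F1), the translated ball is compactly contained in $\inte E_k$. Now slide it back. If it meets $\partial E_k$, the first contact point $z_k$ lies in $O_k^+\cap B_6$, and~\eqref{touch} holds for $E_k$ at $z_k$. Should this happen for infinitely many $k$, we could pass to the limit with $\rho$ fixed and small, and contradict~\eqref{wedgegain}. Hence $O_k^+\cap B_1\subset E_k$ for large $k$.
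\end{proof}

From now on we treat together the setting of the Introduction and the model problem, for which we take $N:=B_4$. We fix a smooth open set $U\Subset N$ and a cutoff $\xi\in C^\infty_c(U,[0,1])$. In the first setting $\xi=1$ near $\overline\Omega$. In the model problem $U=B_3$ and $\xi=1$ in $B_1$.

Ordered minimizers share part of their boundaries. The following approximation provides the room needed to start sliding.

\begin{lemma}\label{approx}
Let $E$ be a minimizer with admissible datum, or a global minimizer. For small $\eta>0$ there is a set $E_\eta\subset E$ that minimizes between $O^\pm_\eta$ in $U$ and satisfies
$$\overline{E_\eta}\cap\overline U\subset\inte E.$$
Along a sequence $\eta\to0$, these sets converge to a set $E^*\subset E$ that minimizes between $O^\pm$ in $U$ and agrees with $E$ outside $U$.
\end{lemma}

\begin{proof}
Let $X_\eta$ equal $E$ outside $N$, and
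$$X_\eta:=\big(\{x:\dist(x,\overline{E^c})>\eta\}\cup O_\eta^-\big)\cap O_\eta^+\qquad\text{in }N.$$
Then $X_\eta\subset E$, and $X_\eta\to E$ because $|\partial E\cap N|=0$. Let $E_\eta$ minimize between $O_\eta^\pm$ in $U$ and agree with $X_\eta$ outside $U$.

Fix $\eta$ and $U\Subset U'\Subset N$. For a small vector $v$, let $S:=((E_\eta+v)\setminus E)\cap U'$. In $U'$ we have $X_\eta+v\subset E$ and $O_\eta^\pm+v\subset O^\pm$. Hence $S\subset U+v$, and $S$ can be removed from $E_\eta+v$ and added to $E$. The rest of $(E_\eta+v)\setminus E$ lies in $(X_\eta+v)\setminus X_\eta$, at a fixed distance from $S$. Moreover $E\setminus(E_\eta+v)$ contains $U\cap\{a<0,\ -\eta/2<b<0\}$. Thus~\eqref{cut} gives $c_\eta|S|\le o(1)|S|$ as $v\to0$, with $c_\eta>0$. So $|S|=0$ for all small $v$, which proves the two inclusions. The last claim follows from Lemma~\ref{comp}.
\end{proof}

We now describe the balls to be slid. By a partition of unity, there are smooth vector fields $A$ and $B$ such that, in $N$,
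$$A\cdot\nabla a=1,\quad B\cdot\nabla a=0\quad\text{near }\{a=0\},\qquad\quad
A\cdot\nabla b=0,\quad B\cdot\nabla b=1\quad\text{near }\{b=0\}.$$
In the model problem they are taken constant. The function $\varrho:=\sqrt{a^2+b^2}$ is comparable in $U$ to the distance from $\Gamma$. For small $\e\ge0$ we define centers and radii by
$$T_\e(x):=x+\e\,\xi^2(x)\,(bA+aB)(x),\qquad\varphi_\e(x):=c_1\e\,\xi^2(x)\varrho(x).$$
If $c_1>0$ is small enough and $\varphi_\e(x)>0$, then, for either sign,
\begin{equation}\label{inward}
x\in\overline{O^\pm}\quad\Longrightarrow\quad\overline B_{\varphi_\e(x)}(T_\e(x))\subset O^\pm.
\end{equation}
To see this, let $z$ belong to the ball and put $\e':=\e\xi^2(x)$. If $|a(x)|$ is not small, $a(z)$ has the sign of $a(x)$. Otherwise Taylor's formula gives
$$|a(z)-a(x)-\e'b(x)|\le\e'\varrho(x)/2.$$
The same holds with $a$ and $b$ exchanged. So $a(z),b(z)<0$ when $a(x),b(x)\le0$, and $a(z)>0$ when $a(x),b(x)\ge0$. When $a(x)\ge0\ge b(x)$, the function with the larger absolute value keeps its strict sign. This proves~\eqref{inward}.

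The next lemma replaces~\eqref{touch} when a whole family of balls is used. A closed ball of radius zero is understood as a point.

\begin{lemma}\label{contact}
Let $F$ be a minimizer with admissible datum, or a global minimizer, and let $E\subset F$. Let $\Psi:\R^n\to\R^n$ and $\varphi:\R^n\to[0,\infty)$ be Lipschitz, with $\Psi(x)=x$ and $\varphi(x)=0$ outside $\supp\xi$. Assume that
$$\overline B_{\varphi(x)}(\Psi(x))\subset\overline F\qquad\text{for all }x\in\overline E\cap\supp\xi,$$
and that, for some $x_0\in\overline E$ with $\varphi(x_0)>0$, this ball contains a point $y_0\in\partial F$. Assume that $E$ is a subsolution near $x_0$ and that $F$ is a supersolution near $y_0$.

Put $g:=|D\Psi-I|+|\nabla\varphi|$. Suppose that, for some $d>0$ and some sufficiently small $\e>0$, the maps $\Psi$ and $\varphi$ are $C^2$ in $B_d(x_0)$ and
\begin{equation}\label{hyp}
g\le\e\ \text{ in }\R^n,\qquad|D^2\Psi|+|D^2\varphi|\le\frac\e d\ \text{ in }B_d(x_0),\qquad g(x_0)^2\le\frac{\e\,\varphi(x_0)}d.
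\end{equation}
Then there is a unit vector field $\mathbf n$, constant outside $B_d(x_0)$, such that $\Theta:=\Psi+\varphi\,\mathbf n$ satisfies $|D\Theta-I|\le C\e$, $\Theta(E)\subset F$ and
\begin{equation}\label{contactest}
\int_{F\setminus\Theta(E)}K(y-y_0)\,dy\le C\e\,d^{-s},
\end{equation}
with $C$ depending only on $n$ and $s$.
\end{lemma}

\begin{proof}
Since $|\partial F\cap N|=0$, the open balls of the family lie in $\inte F$. Hence $y_0=\Psi(x_0)+\varphi(x_0)\nu$ for a unit vector $\nu$, and $F$ has an interior ball at $y_0$. Let $g_0:=g(x_0)$ and $w:=D\Psi(x_0)^T\nu+\nabla\varphi(x_0)$, so that $|w-\nu|\le g_0$. Near $x_0$, the function $|\Psi-y_0|-\varphi$ is $C^2$ and nonnegative on $\overline E$. At $x_0$ it vanishes and has gradient $-w\ne0$. So $x_0\in\partial E$, and $E$ has an exterior ball at $x_0$.

Let $\lambda:=|w|$. Choose a rotation $R$ such that $Q:=\lambda R$ satisfies $Q^T\nu=w$ and $|Q-I|\le Cg_0$. The matrix
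$$M:=\frac{Q-D\Psi(x_0)-\nu\otimes\nabla\varphi(x_0)}{\varphi(x_0)}$$
satisfies $M^T\nu=0$ and $|M|\le Cg_0/\varphi(x_0)$. If $g_0=0$, take $\mathbf n:=\nu$. Otherwise let $\ell:=g_0d/\e\le d$, let $\zeta\in C_c^\infty(B_1)$ equal $1$ near the origin, and set
$$\mathbf n:=\frac{V}{|V|},\qquad V(x):=\nu+\zeta\Big(\frac{x-x_0}\ell\Big)M(x-x_0).$$
The range of $M$ is orthogonal to $\nu$, so $|V|\ge1$ and $D\mathbf n(x_0)=M$. Consequently
$$\Theta(x_0)=y_0\qquad\text{and}\qquad D\Theta(x_0)=\lambda R.$$
By~\eqref{hyp} we have $|M|\ell\le C$ and, in $B_\ell(x_0)$,
$$|\nabla\varphi|\le2g_0,\qquad\varphi\le3\varphi(x_0),\qquad|D\mathbf n|\le C|M|,\qquad|D^2\mathbf n|\le C|M|/\ell.$$
It follows that $|D\Theta-I|\le C\e$ in $\R^n$ and $|D^2\Theta|\le C\e/d$ in $B_d(x_0)$. In particular $\Theta$ is bi-Lipschitz. Since $|\Theta-\Psi|=\varphi$, we also have $\Theta(E)\subset F$ up to a null set.

Because $D\Theta(x_0)$ is conformal, these bounds give
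$$K(\Theta(x)-y_0)\det D\Theta(x)=\lambda^{-s}K(x-x_0)\Big(1+O\big(\e\min\{1,|x-x_0|/d\}\big)\Big).$$
The error term is integrable, with integral $O(\e d^{-s})$. Moreover, the integral of $K(\cdot-y_0)$ over $\Theta(B_\rho(x_0))\triangle B_{\lambda\rho}(y_0)$ is $O(\rho^{1-s})$ as $\rho\to0$. Changing variables, we obtain
\begin{align*}
\int_{\R^n\setminus B_{\lambda\rho}(y_0)}(\chi_F-\chi_{F^c})\,K(y-y_0)\,dy
\ \ge\ &\lambda^{-s}\int_{\R^n\setminus B_\rho(x_0)}(\chi_E-\chi_{E^c})\,K(x-x_0)\,dx\\
&+2\int_{(F\setminus\Theta(E))\setminus B_{\lambda\rho}(y_0)}K(y-y_0)\,dy-C\e d^{-s}-o(1).
\end{align*}
We let $\rho\to0$ and apply (F2) to $F$ and to $E^c$. This gives~\eqref{contactest}.
\end{proof}

As a first application we classify the monotone solutions of the model problem. When the wall is orthogonal to the datum, the classification of the cones follows from~\cite{DSV20a,DSV20b,DSV26}. The proof below is different and covers every angle.

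\begin{proposition}\label{liou}
Let $E$ be a global minimizer such that $E-tB\subset E$ for all $t>0$. Then either $E=\{b<0\}$, or $E$ coincides with $O^+$ or with $O^-$ near the origin.
\end{proposition}

\begin{proof}
{\em Step 1: cones are invariant along $\Gamma$.} Let $\CC\ne O^\pm$ be a cone satisfying the hypotheses. We claim that there is $\kappa>0$ such that, for every $B'\in B+\Gamma$,
\begin{equation}\label{tilt}
\CC-B'\subset\CC\quad\Longrightarrow\quad\CC-B'+\kappa e\subset\CC\quad\text{for all }e\in\Gamma\text{ with }|e|\le1.
\end{equation}
For small $t>0$, the set $S:=\CC-tB'$ is contained in $\CC$, and it is a global minimizer with $b$ replaced by $b+t$. Let $S_\eta\to S^*$ be given by Lemma~\ref{approx}, which is unaffected by this shift. The set $S^*\subset S$ has the same energy as $S$ in $B_3$, so it is also a global minimizer. By (F3), both sets have zero curvature at a common smooth boundary point in $\{a>0\}\setminus\overline{B_3}$. Hence $S^*=S$.

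Let $\Psi_\e:=T_\e+\e\xi^2e$. The condition
$$\overline B_{\varphi_\e(x)}(\Psi_\e(x))\subset\inte\CC\qquad\text{for all }x\in\overline{S_\eta}\cap\supp\xi$$
is open in $\e$ and holds for $\e=0$. Suppose that it first fails at some $\e\le\kappa t$, with the ball corresponding to $x_0$ containing a point $y_0\in\partial\CC$. Then $\xi(x_0)>0$, since otherwise this ball has not moved. Also $x_0\in O^+$, so $\varrho_0:=\varrho(x_0)>0$. Translations along $\Gamma$ preserve $O^\pm$. Thus~\eqref{inward} shows that $y_0\in O^+$ and $x_0\notin\overline{O^-}$. So $\CC$ is a supersolution near $y_0$, and $S_\eta$ is a subsolution near $x_0$.

Here $g(x_0)\le C\e\xi(x_0)$. Hence~\eqref{hyp} holds with $d=c\varrho_0$ and with $C\e$ in place of $\e$. The map $\Theta$ of Lemma~\ref{contact} changes $a$ and $b$ by at most $C\e\min\{\varrho,1\}$, and $S_\eta\subset\{a>0\}\cup\{b<-t\}$. For $\kappa$ small it follows that
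$$\CC\setminus\Theta(S_\eta)\supset\{a<b<0\}\cap\{b>-t/2\}.$$
Since $\dist(y_0,\Gamma)\le C\varrho_0$, estimate~\eqref{contactest} gives
$$c\,\varrho_0^{-s}\min\{1,t/\varrho_0\}\le C\e\,\varrho_0^{-s}.$$
As $\varrho_0\le C$ and $\e\le\kappa t$, this is impossible for a small $\kappa$, independent of $t$, $\eta$ and $B'$.

We can therefore take $\e=\kappa t$ and let $\eta\to0$, to find $\Psi_{\kappa t}(S\cap B_1)\subset\CC$. Dilating by $1/t$ and letting $t\to0$ proves~\eqref{tilt}. By iteration, $\CC-B+e\subset\CC$ for every $e\in\Gamma$. By homogeneity, $\CC-tB+e\subset\CC$ for all $t>0$ and $e\in\Gamma$. Letting $t\to0$, we conclude that $\CC$ is invariant along $\Gamma$.

{\em Step 2: cones are flat.} By Step~1 and monotonicity, $\CC\cap\{a>0\}=\{a>0,\ b<\alpha a\}$ for some $\alpha\in\R$. If $\alpha\ne0$, then $\CC$ strictly contains, or is strictly contained in, the half-space $\{b<\alpha a\}$. This contradicts $H_\CC=0$ on their common face. Hence $\CC=\{b<0\}$.

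{\em Step 3: the general case.} Let $\mathcal U(x,z)$ be the extension of $\chi_E-\chi_{E^c}$ to $\R^{n+1}_+$ from~\cite[Section~7]{CRS}, and set
$$W(r):=r^{s-n}\int_{B_r^+}z^{1-s}|\nabla\mathcal U|^2\,dx\,dz.$$
Radial deformations preserve the cones $O^\pm$. So, by~\cite[Lemma~7.2]{CRS}, $\mathcal U$ is stationary under them, which gives the usual identity
$$W'(r)=2r^{s-n}\int_{\partial B_r\cap\{z>0\}}z^{1-s}|\partial_r\mathcal U|^2.$$
Thus the monotonicity formula of~\cite[Section~8]{CRS} holds for the model problem, as was used in~\cite{DSV20a}: $W$ is nondecreasing, and it is constant only for cones. The energy bound and the energy convergence in Lemma~\ref{comp} imply, as in~\cite[Propositions~7.1 and~9.1]{CRS}, that $W$ is bounded and passes to the limit along sequences of global minimizers. Hence subsequential limits of $E/r$, as $r\to0$ and as $r\to\infty$, are monotone minimizing cones.

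If one of these limits is $O^+$ or $O^-$, we conclude by Lemma~\ref{stable}. Otherwise both are $\{b<0\}$. Then $W$ is constant, and $E=\{b<0\}$.
\end{proof}

It remains to see how two almost flat surfaces separate. We first record how the curvature changes under a small deformation (compare~\cite{Coz}). Let $\partial S$ be a $C^2$ graph near $x\in\partial S$. Let $\Theta$ be Lipschitz, with $|D\Theta-I|\le\e$ in $\R^n$ and $|D^2\Theta|\le\e$ near $x$. Define $f$ by
$$K(\Theta(x+z)-\Theta(x))\det D\Theta(x+z)=(1+\e f(z))\,K(z).$$
Then $|f|\le C$, and $|f(z)-f(-z)|\le C|z|$ for small $z$. A change of variables gives
\begin{equation}\label{var}
H_{\Theta(S)}(\Theta(x))-H_S(x)=\e\int_{\R^n}(\chi_{S^c}-\chi_S)(x+z)\,f(z)\,K(z)\,dz.
\end{equation}
Pairing $z$ with $-z$ shows that a small ball $B_\rho$ contributes at most $C\rho^{1-s}$ to this principal value integral. In particular the right-hand side is $O(\e)$. The constants depend only on $n$, $s$, the $C^2$ bound and the size of the neighborhood.

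For $E\subset F$ we measure the separation at scale $r$ around $p$ by
$$\DD(E,F;p,r):=r^s\int_{F\setminus E}\frac{dy}{(r+|y-p|)^{n+s}}.$$
This quantity is scale invariant, and is bounded by a constant depending only on $n$ and $s$. We write $x=(x',x_n)\in\R^{n-1}\times\R$.

\begin{lemma}\label{growth}
There is $\lambda_0\in(0,1)$, depending only on $n$ and $s$, with the following property. Let $E_k\subset F_k$ converge in $L^1_{\rm loc}$ to $\{x_n<0\}$, with $D_k:=\DD(E_k,F_k;0,1)>0$. Assume that each compact subset of $\{x_1>0,\ x_n=0\}$ has a neighborhood in which, for large $k$, these sets are subgraphs of functions $u_k\le v_k$ tending to zero in $C^2$, with $H_{F_k}=0$ and $H_{E_k}=o(D_k)$ uniformly. Then
$$\DD(E_k,F_k;0,\lambda_0)\ge2D_k\qquad\text{for large }k.$$
\end{lemma}

\begin{proof}
Let $\sigma:=\frac{1+s}2<1$. The operator
$$\mathcal L\psi(x'):=\int_{\R^{n-1}}\frac{\psi(y')-\psi(x')}{|x'-y'|^{n+s}}\,dy'$$
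is a negative multiple of $(-\Delta)^\sigma$. By~\cite{Get}, the function $\psi_0:=(1-|x'-e_1|^2)_+^\sigma$ satisfies $\mathcal L\psi_0=-C_0$ in $\{\psi_0>0\}$, with $C_0>0$. Let $\psi:=h(\psi_0)$, where $h$ is smooth and convex, vanishes near $0$, and has $0\le h'\le1$. Then $\psi$ is smooth and compactly supported in $\{x_1>0\}$. By convexity, $\mathcal L\psi\ge-C_0$ on its support. Given $\lambda_0$, we take $h$ so close to the identity that
\begin{equation}\label{mass}
\int_{\{|x'|<\lambda_0/2\}}\psi\ge c\,\lambda_0^{n-1+\sigma}.
\end{equation}
The constants $c$ and $C$ in this proof depend only on $n$ and $s$.

For large $k$ we have $u_k<v_k$ on $\supp\psi$, since at a common boundary point we would have $H_{E_k}-H_{F_k}\ge cD_k$. Let $\mu_k>0$ be the largest number such that $u_k+\mu_kD_k\psi\le v_k$ on $\supp\psi$. Equality holds at some $x_k'$. We claim that $\mu_k\ge c$, and we may assume $\mu_k\le1$.

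Let $\widetilde E_k\subset F_k$ be obtained from $E_k$ by raising the graph of $u_k$ by $\mu_kD_k\psi$. At the point $P_k:=(x_k',v_k(x_k'))$,
\begin{equation}\label{low}
H_{\widetilde E_k}(P_k)=2\int_{F_k\setminus\widetilde E_k}K(y-P_k)\,dy\ge cD_k(1-C\mu_k).
\end{equation}
On the other hand, $\widetilde E_k$ is the image of $E_k$ under $x\mapsto x+\mu_kD_k\psi(x')\zeta(x_n)e_n$, where $\zeta$ is a fixed cutoff with small support, equal to $1$ near $0$. Note that $D_k\to0$. We apply~\eqref{var} at $(x_k',u_k(x_k'))$. The integral there changes by $o(1)$ if $E_k$ is replaced by $\{x_n<u_k(x_k')\}$: on $B_\rho$ both contributions are $O(\rho^{1-s})$, and outside $B_\rho$ we use the $L^1_{\rm loc}$ convergence. For the half-space, the left-hand side of~\eqref{var} is the curvature of the subgraph of $\mu_kD_k\psi$, which is $-2\mu_kD_k\mathcal L\psi(x_k')+o(D_k)$. Therefore
$$H_{\widetilde E_k}(P_k)\le2C_0\mu_kD_k+o(D_k).$$
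Together with~\eqref{low}, this proves the claim.

By~\eqref{mass}, we get $\DD(E_k,F_k;0,\lambda_0)\ge c\lambda_0^{\sigma-1}D_k$ for large $k$. It suffices to take $\lambda_0$ small.
\end{proof}

\section{Proof of Theorem~\ref{T1}}\label{S3}

We return to the setting of the Introduction. Let $\xi_0\ge0$ be a smooth cutoff, equal to $1$ near $\overline\Omega$ and supported in $\{\xi=1\}$. Let $\beta_t$ be the flow of $-\xi_0B$. For $t\ge0$, this flow preserves $\Omega$ and maps $O^+$ into itself. Near $\Gamma$, for small $t$, it satisfies $a\circ\beta_t=a$ and $b\circ\beta_t=b-t$.

Let also $Y$ be any smooth vector field supported in $\{\xi=1\}$, tangent to $\{a=0\}$ and to $\{b=0\}$, with $\|Y\|_{C^3}\le1$. Its flow $\Phi_t$ preserves $\Omega$, $O^\pm$ and $\Gamma$. The main step is to show that a minimizer can be moved by these flows, by an amount proportional to the added mass.

\begin{proposition}\label{slide}
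There is $c_0>0$, depending only on $n$, $s$, $N$, $a$ and $b$, such that, for $E$ and $F$ as in Theorem~\ref{T1} and $Y$ as above,
$$T_\e\circ\beta_t\circ\Phi_\e(E)\subset F\qquad\text{whenever }0\le t\le\e\le c_0\,\delta(G,G').$$
\end{proposition}

\begin{proof}
Write $\delta:=\delta(G,G')$, and note that $\delta\le C$. Choose $G\subset G''\subset G'$ with $\delta(G'',G')=\delta/2$. We apply Lemma~\ref{approx} to a minimizer with datum $G''$, and obtain sets $E_\eta\to E^*$. The limit is a minimizer with datum $G''$, so it contains $E$. It is therefore enough to prove that, for all small $\eta$ and all $\e\le c_0\delta$,
\begin{equation}\label{family}
\overline B_{\varphi_\e(x)}(T_\e(x))\subset\inte F\qquad\text{for all }t\in[0,\e]\text{ and }x\in\beta_t\circ\Phi_\e\big(\overline{E_\eta}\cap\supp\xi\big).
\end{equation}
This condition is open in $\e$ and holds for $\e=0$. If no $c_0$ works, then for every $k$ there are data, minimizers, a field $Y$ and a number $\eta$ for which~\eqref{family} first fails at some
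$$0<\e\le\delta/k.$$
We omit the index $k$, and take all limits as $k\to\infty$ along subsequences.
\medskip

{\em Step 1: the contact point.} All the balls in~\eqref{family} lie in $\overline F$. One of them, corresponding to some $t\in[0,\e]$ and to $x=\Xi(x_0)$, where $\Xi:=\beta_t\circ\Phi_\e$, contains a point $y_0\in\partial F$.

We have $\xi(x)>0$, since otherwise this ball has not moved. The point $x_0$ lies in $\overline{O_\eta^+}$, and $\Xi$ is uniformly bi-Lipschitz and maps $O^+$ into itself. Hence $x\in O^+$ and
\begin{equation}\label{eta}
\varrho_0:=\varrho(x)\ge c\eta.
\end{equation}
By~\eqref{inward}, $y_0\in O^+$ and $x\notin\overline{O^-}$. So $x$ and $x_0$ belong to $\Omega$. It follows that $F$ is a supersolution near $y_0$, that $E_\eta$ is a subsolution near $x_0$, and that $\varphi_\e(x)=c_1\e\varrho_0$.

We apply Lemma~\ref{contact} with $\Psi:=T_\e\circ\Xi$, $\varphi:=\varphi_\e\circ\Xi$, $d:=c\varrho_0$, and $C\e$ in place of $\e$. Let $\Theta$ be the resulting map, and put
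$$E':=\Theta(E_\eta),\qquad S:=\Xi(E_\eta),\qquad\widetilde\Theta:=\Theta\circ\Xi^{-1}.$$
Then $E'=\widetilde\Theta(S)$ and $|\widetilde\Theta-T_\e|=\varphi_\e$. In particular $|\widetilde\Theta(z)-z|\le C\e\varrho(z)$. Since all the balls in~\eqref{family} lie in $\overline F$, we also have
\begin{equation}\label{more}
\widetilde\Theta(\beta_{t'}(S))\subset F\qquad\text{for all }t'\in[0,\e-t].
\end{equation}

{\em Step 2: choice of a scale.} Let $p\in\Gamma$ be a point closest to $x$, and let $\DD(r):=\DD(E',F;p,r)$. We have $|y_0-p|\le C\varrho_0$ and $G'\setminus G''\subset F\setminus E'$. Using~\eqref{contactest}, we obtain
\begin{equation}\label{two}
c\,\delta\,r^s\le\DD(r)\le C\e\,(r/\varrho_0)^s\qquad\text{for }\varrho_0\le r\le\varrho_0+1.
\end{equation}
In particular $\varrho_0^s\le C/k$. Let $M:=k^{s/4}$. For large $k$, by~\eqref{two} and continuity, there is a {\em smallest} $r\ge\varrho_0$ such that
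$$\DD(r)=M\e.$$
We fix this $r$. Then $\DD<M\e$ on $[\varrho_0,r)$, and $cM\varrho_0^s\le r^s\le CM/k$. Hence
\begin{equation}\label{scales}
M\to\infty,\qquad\varrho_0/r\to0,\qquad Mr\to0,\qquad M\e\to0.
\end{equation}
By the definition of $\DD$, for every $R>0$,
\begin{equation}\label{small}
|(F\setminus E')\cap B_{Rr}(p)|\le C_R\,M\e\,r^n.
\end{equation}

Near $p$ we have $S\subset\{a>0\}\cup\{b<-t\}$. Therefore $F\setminus E'$ contains
$$B_r(p)\cap\{a<-C\e r\}\cap\{-t+C\e r<b<0\}.$$
By~\eqref{small}, $\min\{t/r,1\}\le CM\e$. In view of~\eqref{scales},
\begin{equation}\label{tsmall}
t\le CM\e r,\qquad\text{so that }t=o(r)\text{ and }t\le\e/2.
\end{equation}

{\em Step 3: the blow-up is a half-space.} Let $\widetilde p:=\Phi_\e^{-1}(p)\in\Gamma$. We may assume that $p$ and $\widetilde p$ converge to some $p_\infty\in\Gamma$. By~\eqref{eta} and~\eqref{scales},
$$\widehat E:=(E_\eta-\widetilde p)/r\qquad\text{and}\qquad\widehat F:=(F-p)/r$$
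are blow-up sequences for the model problem defined by the differentials of $a$ and $b$ at $p_\infty$. By~\eqref{tsmall}, both $\Xi$ and $\Theta$ send $\widetilde p$ to $p+o(r)$. Their differentials are $I+O(\e)$. So $\widehat E$, $(S-p)/r$ and $(E'-p)/r$ have the same limit $E_\infty$. By~\eqref{small}, this is also the limit of $\widehat F$.

We claim that $E_\infty$ is monotone. By~\eqref{more}, \eqref{small} and~\eqref{tsmall},
$$|(\beta_{t'}(S)\setminus S)\cap B_{Rr}(p)|\le C_R\,M\e\,r^n\qquad\text{for all }t'\in[0,\e/2].$$
Given $h>0$, let $J:=\lceil2hr/\e\rceil$ and $t':=hr/J$. The set $\beta_{hr}(S)\setminus S$ is covered by the sets $\beta_{jt'}(\beta_{t'}(S)\setminus S)$ with $0\le j<J$. Thus
$$|(\beta_{hr}(S)\setminus S)\cap B_{Rr}(p)|\le C_{R,h}\,M(\e+r)\,r^n=o(r^n).$$
In the limit, $E_\infty-hB(p_\infty)\subset E_\infty$, as claimed.

We now apply Proposition~\ref{liou}. If $E_\infty$ coincided with the upper obstacle near the origin, Lemma~\ref{stable} would give $F=O^+$ in $B_{cr}(p)$. This is impossible, because $y_0\in\partial F\cap O^+$ and $|y_0-p|=o(r)$. If it coincided with the lower obstacle, we would have $E_\eta=O_\eta^-$ in $B_{cr}(\widetilde p)$. This is impossible too, because $x_0\in\overline{E_\eta}\cap\Omega$ and $|x_0-\widetilde p|=o(r)$. Hence $E_\infty$ is the half-space tangent to the datum.
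\medskip

{\em Step 4: the contradiction.} We rotate so that $E_\infty=\{x_n<0\}$ and the part of $\partial E_\infty$ inside the limit domain is $\{x_1>0,\ x_n=0\}$. Near each compact subset of this half-hyperplane, (F3) shows that $\partial\widehat E$ and $\partial\widehat F$ are graphs with zero curvature that tend to zero in $C^2$.

The ball $B_d(x_0)$ shrinks to the origin after rescaling. Outside it, $\Theta=\Psi+\varphi\,\mathbf n$ with $\mathbf n$ constant. So the rescaled map $\Theta$ has second derivatives $O(\e)$ near the compact set. There, the boundary of $(E'-p)/r$ is a graph tending to zero in $C^2$, and by~\eqref{var} its curvature is $O(\e)=o(\DD(r))$. Lemma~\ref{growth} yields
$$\DD(\lambda_0r)\ge2\DD(r)=2M\e.$$
Since $\varrho_0<\lambda_0r<r$ for large $k$, this contradicts the choice of $r$.
\end{proof}

We can now prove Theorem~\ref{T1}. For $\theta\in(0,1)$ let $G_\theta:=G\cup(G'\cap B_{R_\theta})$, with $R_\theta$ chosen so that $\delta(G,G_\theta)=\theta\,\delta(G,G')$. Let $E^\theta$ be a minimizer with datum $G_\theta$. These sets increase with $\theta$ and lie between $E$ and $F$.
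\medskip

{\em The case $p=q$.} Suppose that $E$ is not empty at $p$ and that $F$ is not full at $p$. Then no $E^\theta$ sticks at $p$.

Take any sequence $r_k\to0$. Along a subsequence, $(E^\theta-p)/r_k$ converges to a set $S_\theta$ for every rational $\theta$. For real $\theta$, let $S_\theta^-$ be the union of the sets $S_{\theta'}$ over rational $\theta'<\theta$, and let $S_\theta^+$ be their intersection over rational $\theta'>\theta$. The sets $S_\theta^+\setminus S_\theta^-$ are pairwise disjoint. So $S_\theta^-=S_\theta^+$ for all but countably many $\theta$, and for these values $(E^\theta-p)/r_k$ converges to $S_\theta^-$.

Given $h>0$ and rationals $\theta'<\theta''$, we apply Proposition~\ref{slide} to $E^{\theta'}$ and $E^{\theta''}$, with $Y=0$ and $t=\e=hr_k$. The map $T_\e$ fixes $p$ and $DT_\e\to I$. Hence $S_{\theta'}-hB(p)\subset S_{\theta''}$, and so
$$S_\theta^--hB(p)\subset S_\theta^+.$$
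Thus, for all but countably many $\theta$, the limit of $(E^\theta-p)/r_k$ satisfies the hypothesis of Proposition~\ref{liou}. By Lemma~\ref{stable}, it cannot coincide with an obstacle near the origin, since $E^\theta$ does not stick at $p$. It is therefore the half-space tangent to the datum at $p$. By monotonicity in $\theta$, the same holds for every $\theta\in(0,1)$. As the sequence $r_k$ was arbitrary, $(E^\theta-p)/r$ converges to this half-space as $r\to0$.

By (F3) and Lemma~\ref{growth}, the positive function $\DD(r):=\DD(E^{1/3},E^{2/3};p,r)$ then satisfies $\DD(\lambda_0r)\ge2\DD(r)$ for all small $r$. This contradicts its boundedness.
\medskip

{\em The general case.} Let $0<|p-q|\le c\,\delta(G,G')$, with $c$ small. Near $p$, use coordinates that include $a$ and $b$, and cut off a constant vector field parallel to $\Gamma$. This gives a field $Y$ as above such that
$$\Phi_\e(p)=q\qquad\text{for some }\e\le C|p-q|\le c_0\,\delta(G,G')/3.$$
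Suppose that $E$ is not empty at $p$. By the first case, $E^{1/3}$ is full at $p$. So $\Phi_\e(E^{1/3})$ is full at $q$. By Proposition~\ref{slide} with $t=0$, the set $E^{2/3}$ contains $T_\e(\Omega\cap B_\rho(q))$ for some $\rho>0$. Since $T_\e$ fixes $q$ and is $C^1$-close to the identity, $E^{2/3}$ is not empty at $q$. Using the first case again, we conclude that $F$ is full at $q$. \qed

\section{Proof of Theorem~\ref{T2}}\label{S4}

For $p\in\Gamma$ we define
$$\tau(p):=\inf\{t\in[0,1]:\text{ some minimizer with datum }G_t\text{ is not empty at }p\},$$
with $\tau(p):=1$ if there is no such $t$. If $t<\tau(p)$, every minimizer with datum $G_t$ is empty at $p$. If $t>\tau(p)$, some minimizer with a smaller parameter is not empty at $p$. Theorem~\ref{T1} then shows that every minimizer with datum $G_t$ is full at $p$.

Suppose now that $\tau(p)<t<t'<\tau(q)$. Then $E_t$ is not empty at $p$, and $E_{t'}$ is not full at $q$. By Theorem~\ref{T1},
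$$|p-q|>c\,\delta(G_t,G_{t'})\ge cm(t'-t).$$
Letting $t\to\tau(p)$ and $t'\to\tau(q)$ gives the Lipschitz bound.

If $n=2$, the set $\Gamma$ is finite, so $\tau$ takes finitely many values. If $n\ge3$, the rectifiability of almost every level set and the bound~\eqref{coarea} follow from the coarea formula for Lipschitz functions on $\Gamma$; see~\cite[Theorem~3.2.22]{Fed}. \qed

\begin{proof}[Proof of Corollary~\ref{graphs}]
By~\cite{DSV16}, the functions $u_t$ are uniformly continuous in $\omega$, and they are bounded there uniformly in $t$. Let $R$ exceed $1+|u_t|+|v|$ on $\omega$ for all $t$. Choose a smooth bounded open set $\Omega$ with $\omega\times(-R,R)\subset\Omega\subset\omega\times\R$. The subgraph of $u_t$ is a minimizer in $\Omega$ with datum $G_t:=\{x_n<v(x')+t\psi(x')\}$. These data satisfy the hypotheses of Theorem~\ref{T2}, with $b(x):=x_n-v(x')$, and $\Gamma$ is the graph of $v$ over $\partial\omega$. If the subgraph is full at $(x',v(x'))\in\Gamma$, the trace of $u_t$ at $x'$ is larger than $v(x')$. If it is empty there, the trace is smaller.
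\end{proof}

\section{Further remarks on Theorem~\ref{T2}}\label{S5}

In the plane, Theorem~\ref{T2} says that a generic minimizer sticks at every point of $\Gamma$. In higher dimension this is false. A minimizer can be full on one part of $\Gamma$ and empty on another, and the transition persists under perturbations.

\begin{proposition}\label{sharp}
For every $n\ge3$ and $s\in(0,1)$ there are an ellipsoid $\Omega$ and a family $G_t$ as in Theorem~\ref{T2} such that
$$\HH^{n-3}(Z(E_t))>0$$
for every $t\in(0,1)$ and every minimizer $E_t$ with datum $G_t$.
\end{proposition}

\begin{proof}
For small $\kappa>0$, let
$$\Omega:=\{x_1^2+\kappa^{-2}(x_2^2+\dots+x_n^2)<100\},\qquad p:=-10e_1,\qquad q:=10e_1,$$
and
$$G_t:=\big(\{x_n<0\}\cup B_{1+t}(p+5e_n)\big)\setminus B_1(q-5e_n).$$
These data satisfy the hypotheses of Theorem~\ref{T2}, and $p,q\in\Gamma=\partial\Omega\cap\{x_n=0\}$.

Let $z_n=0$, with $|z-p|\le2$ or $|z-q|\le2$. Of the two balls in the definition of $G_t$, the nearer one lies within distance $7.5$ of $z$, and the other one is at distance at least $16$. The ratio of their volumes is at most $2^n$. Hence, for $\rho\in(0,1)$ and $t\in[0,1]$,
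\begin{equation}\label{signs}
\int_{\R^n\setminus B_\rho(z)}(\chi_{G_t}-\chi_{G_t^c})(y)\,K(y-z)\,dy\quad
\begin{cases}\ge c&\text{if }|z-p|\le2,\\ \le-c&\text{if }|z-q|\le2.\end{cases}
\end{equation}

For $|x'-p'|<1$, we slide the unit ball centered at $(x',h)$ upwards, with $h\in[-2,-1)$. For small $\kappa$, it starts compactly contained in $\inte E_t$. Suppose that it touches $\partial E_t$ at a point $z$. Then $z\in\overline\Omega\cap\{x_n<0\}\subset O^+$, so~\eqref{touch} holds at $z$. Moreover $|z_n|\le10\kappa$ and $|z'-p'|\le2$. As $\kappa\to0$, we have $|E_t\triangle G_t|\le|\Omega|\to0$. Choosing first $\rho$ and then $\kappa$ small, independently of $t$, we contradict~\eqref{signs}.

Thus $E_t$ contains $\{x_n<0\}$ near $p$, and it is not empty at $p$ for any $t\in[0,1]$. The same argument for the complement shows that $E_t$ is not full at $q$. By Theorem~\ref{T1}, for $t\in(0,1)$ the set $E_t$ is full at $p$ and empty at $q$.

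The points where $E_t$ is full and those where it is empty form disjoint open subsets of $\Gamma$, and $\Gamma$ is diffeomorphic to $S^{n-2}$. Take a stereographic chart containing $p$ and $q$. Every segment parallel and close to the one joining their images must meet the image of $Z(E_t)$. So the projection of this image along the segments contains an open subset of $\R^{n-3}$. Hence $\HH^{n-3}(Z(E_t))>0$.
\end{proof}

For this family, Theorem~\ref{T2} and Proposition~\ref{sharp} give $0<\HH^{n-3}(Z(E_t))<\infty$ for almost every $t$.

\end{document}
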